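\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\boA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title{Short loops and small minimal surfaces in hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete orientable hyperbolic $3$-manifold of volume $V\le\infty$. We prove that if two non-commuting loops at a point of $M$ have length at most $\mu<1$, then $V\le\pi(\log\frac1{1-\mu}-\mu)$. Hence the Margulis constant of orientable hyperbolic $3$-manifolds, previously known to lie between $0.104$ and $0.776$, is larger than $0.588$. By the same method, every closed orientable immersed minimal surface in $M$ has area at least $2\pi(1-e^{-V/2\pi})$. The area bound $2\pi$ sought by Mazet and Rosenberg holds when $V$ is large or infinite. It fails for infinitely many closed manifolds of Heegaard genus $2$ and $3$.
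\end{abstract}

\maketitle

\section{Introduction}

A closed minimal surface in a complete hyperbolic $3$-manifold cannot be arbitrarily small. It has to meet the thick part, and there the monotonicity formula gives it a definite area, which depends on the Margulis constant. Neither the best area bound nor the Margulis constant is known, and in both problems the available lower bounds are far from the examples. In this paper we estimate the two quantities by a single argument. All $3$-manifolds are connected and orientable.

A number $\mu>0$ is a \emph{Margulis number} for $M$ if any two loops of length less than $\mu$ based at the same point commute in $\pi_1(M)$. The \emph{Margulis constant} $\mu_3$ is the largest number which is a Margulis number for every complete hyperbolic $3$-manifold. In 1987 Meyerhoff \cite{Mey} proved $\mu_3\ge0.104$, and to our knowledge this is still the best published lower bound. The Weeks manifold gives $\mu_3\le0.776$ by a computation of Yarmola (see \cite{FPS}). Goerner, Haraway, Hoffman and Trnkov\'a \cite{GHHT} conjecture that it realizes $\mu_3$. They also report unpublished work of Futer, Gabai and Yarmola on this constant, and they explain that the smaller upper bound $0.616$ quoted in \cite{Sha1} most likely came from a different normalization.

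Better estimates are known for restricted classes. The $\log3$ theorem of Culler and Shalen \cite{CS1}, with the tameness and density theorems, shows that $\log 3$ is a Margulis number in infinite volume. The same authors obtained $0.286$ for Haken manifolds \cite{CS2}, and Shalen obtained $0.29$ with finitely many exceptions \cite{Sha2}. Shalen \cite{Sha1} also proved that the volume of $M$ is bounded if some $\mu<\log3$ is not a Margulis number. His bound is explicit for $\mu<\frac12\log3$, and it is about $52.78$ for $\mu=0.29$ (see \cite{FPS}).

Our main result is a bound of this kind which is small enough to be compared with the volumes of actual manifolds. For $0\le m<1$ we set
$$
\psi(m)=\log\frac1{1-m}-m .
$$

\begin{thmA}
Let $M$ be a complete hyperbolic $3$-manifold. Let $G\subset M$ be a connected union of finitely many geodesic segments, of total length $L<2$, such that $\pi_1(G)$ has non-abelian image in $\pi_1(M)$. Then
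$$
\Vol(M)\le\pi\,\psi(L/2).
$$
In particular $\mu<1$ is a Margulis number for $M$ as soon as $\Vol(M)\ge\pi\psi(\mu)$, and
$$
\mu_3>0.588.
$$
\end{thmA}

For $\mu=0.29$ the volume bound is less than $0.17$. A counterexample to the conjecture of \cite{GHHT} must have volume less than $2.27$. The value $0.588$ uses the theorem of Gabai, Meyerhoff and Milley \cite{GMM,Mil} that $\Vol(M)>0.9427$. The volume bound itself relies on no computer calculation, and it uses neither tameness nor density.

We now turn to minimal surfaces. Mazet and Rosenberg \cite{MR1,MR2} define $\boA_1(M)$ as the infimum of the areas of closed embedded minimal surfaces in $M$, the area of a non-orientable surface being counted twice. They proved $\boA_1(M)\ge2\pi$ for finite volume manifolds of Heegaard genus at least $6$. In \cite{MR2} they pose the problem of the genera $2$ to $5$, and they ask whether the bound $2\pi$ holds in infinite volume. Our second result needs no hypothesis on the index, the genus or the embeddedness of the surface.

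\begin{thmB}
Let $\Sigma$ be a closed immersed minimal surface in a complete hyperbolic $3$-manifold of volume $V\le\infty$. Then $|\Sigma|\ge\pi(1-e^{-V/\pi})$. If $\Sigma$ is orientable, then
$$
|\Sigma|\ge2\pi\big(1-e^{-V/2\pi}\big).
$$
\end{thmB}

So the answer in infinite volume is yes, and in every manifold a closed orientable minimal surface has area larger than $7/8$. The third result shows that the bound $2\pi$ is true in large volume but false in general.

\begin{thmC}
\begin{enumerate}
\item There is $V_0$ such that $\boA_1(M)\ge2\pi$ for every complete hyperbolic $3$-manifold with $\Vol(M)>V_0$.
\item For $g=2$ and for $g=3$, there are infinitely many closed hyperbolic $3$-manifolds $M$ of Heegaard genus $g$ with $\boA_1(M)<2\pi$.
\end{enumerate}
\end{thmC}

We do not decide the case of Heegaard genus $4$ or $5$ and volume at most $V_0$, and our $V_0$ is not explicit.

Let us describe the proof of Theorem A. Let $F(t)$ be the least value of $|\partial E|+2\Vol(E)$ among the sets $E$ which contain the $t$-neighborhood of $G$. A component of $M\setminus E$ bounded by a sphere or a torus has volume at most half its boundary area, so it can be added to $E$ at no cost. Hence, as long as $F(t)<2\Vol(M)$, the boundary of a minimizer has Euler characteristic at most $-2$. The parallel sets of this minimizer are competitors for nearby values of $t$, and the Gauss--Bonnet formula gives
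$$
F''\le2F'-8\pi .
$$
Since $F(0)=0$ and $F'(0)\le2\pi L<4\pi$, this inequality cannot hold for all time. So $F$ reaches the value $2\Vol(M)$, and integration bounds that value. For Theorem B we replace $G$ by one side of the minimal surface. In the actual proof the coefficient $2$ is slightly increased, in order to keep the minimizers bounded.

Several ingredients have a history. Bavard and Pansu \cite{BP} and Bray \cite{Bray} use parallel surfaces to differentiate the isoperimetric profile twice. Huisken and Ilmanen \cite{HI} combine minimizing hulls, a control of their topology and the Gauss--Bonnet formula. Functionals made of area and twice the volume appear in \cite{ACG}. The number $2\pi$ is Uhlenbeck's area bound for stable surfaces (see \cite{Has}).

Section~\ref{sec:elem} collects some facts about subsets with abelian fundamental group. In Section~\ref{sec:obst} we study the function $F$ and prove the general volume estimate. It is applied to short loops and short geodesics in Section~\ref{sec:loops}, and to minimal surfaces in Section~\ref{sec:area}. Section~\ref{sec:ex} contains the examples. The regularity of the minimizers is proved in Appendix~\ref{sec:app}.

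\subsection*{Preliminary remarks}
Throughout, $M$ is a complete hyperbolic $3$-manifold; $\pi_1(M)$ need not be finitely generated. We write $|S|$ for the area of a surface, or more generally for the $2$-dimensional Hausdorff measure, and $P(E)$ for the perimeter of a set. The mean curvature $H=k_1+k_2$ of a boundary is the divergence of its outward unit normal $\nu$. A connected subset of $M$, or a connected immersed surface, is called \emph{elementary} if its fundamental group has abelian image in $\pi_1(M)$. Minimal surfaces are assumed to be connected.

\section{Elementary subsets of hyperbolic manifolds}\label{sec:elem}

The results of this section are standard. They will control the topology of our minimizers.

\subsection{A vector field}

\begin{lem}\label{lem:field}
Let $N$ be a complete hyperbolic $3$-manifold with abelian fundamental group. There is a smooth vector field $X$ on $N$ such that $|X|\le1$ and $\nabla X$ is symmetric, with eigenvalues in $[0,1]$ and trace $2$.
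\end{lem}

\begin{proof}
If the group is trivial or parabolic, it preserves a Busemann function, and we take its gradient. The eigenvalues are $0,1,1$. Otherwise the group is generated by a loxodromic transformation. If $r$ is the distance to the axis, we take $X=\nabla\log\cosh r$. The eigenvalues are $\cosh^{-2}r$, $\tanh^2r$ and $1$.
\end{proof}

The divergence of $X$ along any tangent $2$-plane is at least $1$. An elementary closed immersed surface $S$ in $M$ lifts to a cover $N$ as above, so the first variation formula gives
\begin{equation}\label{eq:elem}
|S|\le\int_S|H| .
\end{equation}
In particular a closed minimal surface is never elementary.

\subsection{Spheres and tori}

\begin{lem}\label{lem:tori}
Let $S\subset M$ be an embedded sphere or torus of class $C^1$. Then $S$ separates $M$, and $M\setminus S$ has an elementary component $B_S$ with $2\Vol(B_S)\le|S|$. If $S$ is a sphere, then
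\begin{equation}\label{eq:ball}
2\Big(1+\frac{4\pi}{|S|}\Big)^{1/2}\Vol(B_S)\le|S| .
\end{equation}
\end{lem}

\begin{proof}
A sphere bounds a ball. A compressible torus bounds a solid torus or lies in a ball, and in the latter case it bounds a compact region of that ball. An incompressible torus bounds a product region which is the union of a compact set and a cusp end. (See for instance \cite[Section 3]{Sha1}.) In each case we get an elementary region $B_S$. It lifts isometrically to a cover as in Lemma~\ref{lem:field}, and the divergence theorem gives $2\Vol(B_S)\le|S|$. In the last case we first cut the cusp along tori whose areas go to $0$.

If $S$ is a sphere, $B_S$ lifts to $\HH^3$. Write $|S|=4\pi\sinh^2r$. The isoperimetric inequality of $\HH^3$ gives
$$
\Vol(B_S)\le\int_0^r4\pi\sinh^2s\,ds\le\tanh r\int_0^r4\pi\sinh s\cosh s\,ds=\frac{|S|}2\tanh r,
$$
which is \eqref{eq:ball}.
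\end{proof}

\begin{cor}\label{cor:tori}
Let $E\subset M$ be an open set with compact $C^1$ boundary.
\begin{enumerate}
\item Assume that $E$ is connected and not elementary. If a component $S$ of $\partial E$ is a sphere or a torus, then $B_S$ is a component of $M\setminus\overline E$. If all the components of $\partial E$ are spheres or tori, then $2\Vol(M\setminus E)\le P(E)$.
\item In general, if all the components of $\partial E$ are spheres or tori, then $E$ or $M\setminus E$ has finite volume.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the set $E$ lies in one component of $M\setminus S$, and this cannot be the elementary set $B_S$. So $B_S$ is the component of $M\setminus\overline E$ adjacent to $S$. Each component of $M\setminus\overline E$ is adjacent to some $S$, so the inequality follows by summing. In (2), the function $1_E+\sum_S1_{B_S}$ is constant modulo $2$ outside $\partial E$. So $E$ or $M\setminus\overline E$ lies in $\bigcup_SB_S$.
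\end{proof}

\section{An obstacle problem}\label{sec:obst}

In this section $K\subsetneq M$ is a closed connected set with compact boundary. We write $d=\dist(\cdot,K)$ and $K_t=\{d<t\}$. Notice that $K_t\setminus K$ is bounded. We assume that no $K_t$ with $t>0$ is elementary, and we then call $K$ an \emph{obstacle}. Our aim is to estimate $\Vol(M\setminus K)$.

For $\lambda>2$ and $t>0$ we define
$$
\Phi(E)=P(E)+\lambda\Vol(E\setminus K),\qquad F(t)=F_\lambda(t)=\inf\{\Phi(E)\mid K_t\subset E\subset M\}.
$$
By the coarea formula, $\Phi(K_r)$ is finite for almost every $r$. So $F$ is finite. It is non-negative and non-decreasing, and we set $F(0)=\lim_{t\to0}F(t)$.

\subsection{The minimizers}

\begin{prop}\label{prop:min}
For each $t>0$ there is a connected open set $E\supset K_t$ such that $\Phi(E)=F(t)$ and $\partial E$ is a compact, possibly empty, surface of class $C^{1,1}$.
\end{prop}

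\begin{proof}
A minimizer $E$ exists by compactness in $L^1_{loc}$ and lower semi-continuity of $\Phi$. By Lemma~\ref{lem:reg} in the appendix, we may assume that $E$ is open and that $\partial E$ is locally of class $C^{1,1}$. Outside $\overline{K_t}$, the surface $\partial E$ is smooth with $H=-\lambda$.

Let us prove that $E\setminus K$ is bounded. For $r>t$, set $v(r)=\Vol(E\setminus K_r)$ and $b(r)=|\partial E\setminus K_r|$. We compare $E$ with $E\cap K_r$ and use the coarea formula. For almost every $r$ we get
$$
b(r)+\lambda v(r)\le-v'(r).
$$
Hence $v(r)=O(e^{-\lambda r})$. Since $b$ is non-increasing, we also have $b(r+1)\le v(r)$.

Assume that there is $x\in E$ with $d(x)=r+2$. Let $\widetilde E\subset\HH^3$ be the preimage of $E$ and let $\tilde x$ be a lift of $x$. Either the ball $B(\tilde x,1/2)$ lies in $\widetilde E$, or it meets $\partial\widetilde E$. In the second case we apply the monotonicity formula for surfaces of bounded mean curvature. In both cases
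$$
\Vol\big(\widetilde E\cap B(\tilde x,1)\big)+\big|\partial\widetilde E\cap B(\tilde x,1)\big|\ge c,
$$
where $c>0$ only depends on $\lambda$.

We now bound the multiplicity of the projection $B(\tilde x,1)\to M$. Fix $o\in\partial K$ and let $D$ be the diameter of $\partial K$. Given $\tilde y\in B(\tilde x,1)$, choose a lift $\tilde o$ of $o$ at distance at most $r+3+D$ from $\tilde y$. If a deck transformation $\gamma$ sends $\tilde y$ into $B(\tilde x,1)$, then $\gamma\tilde o\in B(\tilde x,r+4+D)$. The lifts of $o$ are uniformly separated and this ball has volume $O(e^{2r})$. So the multiplicity is $O(e^{2r})$, and
$$
c\le O(e^{2r})\big(v(r+1)+b(r+1)\big)=O(e^{(2-\lambda)r}).
$$
As $\lambda>2$, this bounds $r$.

So $\partial E$ is compact and $E$ has finitely many components. One of them contains the connected set $K_t$. There is no other one, since removing it would decrease $\Phi$.
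\end{proof}

From now on a \emph{minimizer} is a set as in Proposition~\ref{prop:min}.

\subsection{The topology of the minimizers}

\begin{lem}\label{lem:top}
Let $C$ be a real number with $0<C\le2\Vol(M\setminus K)$, and assume $\lambda^2<4+16\pi/C$. If $F(t)<C$ and $E$ is a minimizer for $t$, then $\chi(\partial E)\le-2$.
\end{lem}

\begin{proof}
The set $E$ is connected, and it is not elementary since it contains $K_t$. Assume that a component $S$ of $\partial E$ is a sphere. We have $|S|<C$, so \eqref{eq:ball} gives $\lambda\Vol(B_S)<|S|$. By Corollary~\ref{cor:tori}, $B_S$ is a component of $M\setminus\overline E$. Thus $\Phi(E\cup\overline{B_S})<\Phi(E)$, which is impossible.

If $\partial E$ is empty or consists of tori, Corollary~\ref{cor:tori} gives
$$
2\Vol(M\setminus K)\le P(E)+2\Vol(E\setminus K)\le F(t)<C,
$$
which is also impossible. So the closed orientable surface $\partial E$ has no sphere component, and it has a component of genus at least $2$.
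\end{proof}

\subsection{The differential inequality}

\begin{lem}\label{lem:ode}
Let $t>0$ and let $E$ be a minimizer for $t$. There is a smooth function $f$, defined near $0$, such that $f(0)=F(t)$, $F(t+s)\le f(s)$ and
$$
f''(0)-\lambda f'(0)\le4\pi\chi(\partial E).
$$
Moreover $F$ is continuous.
\end{lem}

\begin{proof}
Let $E_0=E$. Let $E_s=\{\dist(\cdot,E)<s\}$ for $s>0$, and $E_s=\{\dist(\cdot,M\setminus E)>|s|\}$ for $s<0$. The triangle inequality gives
$$
K_{t+s}\subset E_s\qquad\text{for all }s>-t .
$$
Indeed, for $s>0$ the set $K_{t+s}$ is the $s$-neighborhood of $K_t$. For $s<0$, a point with $d<t-|s|$ is at distance larger than $|s|$ from $\{d\ge t\}$, which contains $M\setminus E$. So $f(s)=\Phi(E_s)$ satisfies $F(t+s)\le f(s)$ and $f(0)=F(t)$.

Since $\partial E$ is compact and $C^{1,1}$, its normal exponential map is bi-Lipschitz onto a two-sided neighborhood (see \cite{Fed}). The principal curvatures are defined almost everywhere and are bounded. For $|s|$ small we get
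\begin{gather*}
p(s):=P(E_s)=\int_{\partial E}(\cosh s+k_1\sinh s)(\cosh s+k_2\sinh s),\\
f(s)=p(s)+\lambda\Vol(E\setminus K)+\lambda\int_0^sp .
\end{gather*}
The Gauss equation and the Gauss--Bonnet formula give $\int_{\partial E}(k_1k_2-1)=2\pi\chi(\partial E)$. This identity extends to $C^{1,1}$ surfaces by smooth approximation in $C^1\cap W^{2,2}$. Hence
$$
p''(0)=\int_{\partial E}(2+2k_1k_2)=4p(0)+4\pi\chi(\partial E),
$$
and
$$
f''(0)-\lambda f'(0)=p''(0)-\lambda^2p(0)\le4\pi\chi(\partial E).
$$

As $F$ is non-decreasing, the existence of $f$ shows that $F$ is right continuous. If $t_j$ increases to $t$, a subsequence of minimizers for $t_j$ converges in $L^1_{loc}$ to a set which contains $\bigcup_jK_{t_j}=K_t$ up to a null set. So $F(t)\le\lim F(t_j)$, and $F$ is left continuous.
\end{proof}

\subsection{The volume estimate}

We can now bound the volume of $M\setminus K$ using only the behavior of $F$ near $0$.

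\begin{prop}\label{prop:main}
Let $K$ be an obstacle, $a\ge0$ and $0\le m<1$. Assume that for every $\lambda>2$
\begin{equation}\label{eq:init}
F_\lambda(0)\le a\qquad\text{and}\qquad\limsup_{t\to0}\frac{F_\lambda(t)-F_\lambda(0)}t\le2\pi\lambda m .
\end{equation}
Then $\Vol(M\setminus K)\le\frac a2+\pi\psi(m)$.
\end{prop}

\begin{proof}
We may assume $a<2\Vol(M\setminus K)$. Fix a real number $C$ with $a<C\le2\Vol(M\setminus K)$. Take $\lambda>2$ so close to $2$ that $\lambda^2<4+16\pi/C$ and $m':=\lambda^2m/4<1$. Let $[0,T)$, with $0<T\le\infty$, be the interval on which $F<C$.

We use the variable $x=e^{\lambda t}$ and define $g(x)=F(t)-8\pi t/\lambda$. We have
$$
\lambda^2x^2\partial_x^2=\partial_t^2-\lambda\partial_t .
$$
So, by Lemmas~\ref{lem:top} and \ref{lem:ode}, at each point of $(1,e^{\lambda T})$ the continuous function $g$ is touched from above by a smooth function whose second derivative at that point is non-positive. This implies that $g$ is concave. Otherwise, for some affine function $l$ and some $\delta>0$, the function $g-l-\delta x^2$ would have an interior minimum, and there the touching function would have second derivative at least $2\delta$.

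By \eqref{eq:init}, the right derivative of $g$ at $1$ is at most $2\pi m-8\pi/\lambda^2=-8\pi(1-m')/\lambda^2$. So for $t<T$, concavity gives
$$
F(t)\le a+\frac{8\pi}{\lambda^2}\big(\log x-(1-m')(x-1)\big).
$$
The right-hand side goes to $-\infty$ as $x\to\infty$, while $F\ge0$. So $T$ is finite, and $F(T)=C$ by continuity. The expression in parentheses is maximal at $x=1/(1-m')$, where it equals $\psi(m')$. Thus
$$
C\le a+\frac{8\pi}{\lambda^2}\psi(m').
$$
We let $\lambda\to2$ and then $C\to2\Vol(M\setminus K)$.
\end{proof}

The hypothesis \eqref{eq:init} follows from a bound on the area and on the mean curvature of $\partial K$. We state it in a form which does not require $\partial K$ to be smooth.

\begin{cor}\label{cor:mean}
Let $K$ be an obstacle and let $a,\kappa\ge0$. Assume that $\Vol(K_t\setminus K)\le at+o(t)$ as $t\to0$. Assume also that for each $\kappa'>\kappa$ there is $\tau>0$ such that $\Delta d\le\kappa'$ on $K_\tau\setminus K$ in the sense of distributions. If $m=(2+\kappa)a/4\pi$ is less than $1$, then
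$$
\Vol(M\setminus K)\le\frac a2+\pi\psi(m).
$$
\end{cor}

\begin{proof}
By the coarea formula,
$$
F(0)\le\frac1t\int_0^t\Phi(K_r)\,dr\le\Big(\frac1t+\lambda\Big)\Vol(K_t\setminus K).
$$
So $F(0)\le a$.

Now let $0<s<t<t+\delta<\tau$. Let $E$ be a minimizer for $s$ and set $U=M\setminus\overline E$. Consider the Lipschitz functions
$$
\eta=\min\big(1,(t+\delta-d)_+/\delta\big),\qquad w_j=\min\big(1,j\dist(\cdot,E)\big).
$$
The product $\eta w_j$ has compact support in $K_\tau\setminus K$. We test the inequality $\Delta d\le\kappa'$ against it and let $j\to\infty$. This gives
\begin{equation}\label{eq:test}
\frac1\delta\Vol\big(U\cap\{t<d<t+\delta\}\big)\le\int_{\partial E}\eta+\kappa'\int_U\eta .
\end{equation}
For $r\in(t,t+\delta)$, the set $E\cup K_r$ contains $K_t$. Hence
$$
F(t)\le|\partial E\cap\{d\ge r\}|+|U\cap\{d=r\}|+\lambda\Vol(E\setminus K)+\lambda\Vol(U\cap K_r).
$$
We average over $r$. The first term gives $\int_{\partial E}(1-\eta)$, the second gives the left-hand side of \eqref{eq:test}, and the last gives $\lambda\int_U\eta$. Therefore
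$$
F(t)\le F(s)+(\lambda+\kappa')\int_U\eta\le F(s)+(\lambda+\kappa')\Vol(K_{t+\delta}\setminus K).
$$
Let $s\to0$, take $\delta=t^2$, and then let $t\to0$ and $\kappa'\to\kappa$. The upper limit in \eqref{eq:init} is at most $(\lambda+\kappa)a\le2\pi\lambda m$. So Proposition~\ref{prop:main} applies.
\end{proof}

\section{Short loops and short geodesics}\label{sec:loops}

In this section the obstacle is a graph or a tube.

\subsection{The Margulis constant}

\begin{proof}[Proof of Theorem A]
The set $K=G$ is an obstacle of volume $0$. In $\HH^3$, the $t$-neighborhood of a segment of length $\ell$ has volume $O(t^2)$, and its boundary has area $\pi\ell\sinh2t+4\pi\sinh^2t$. Fix a lift of each segment of $G$. The projections of their $t$-neighborhoods cover $K_t$, and the projections of the boundaries cover $\partial K_t$. Hence
$$
0\le F_\lambda(t)\le\Phi(K_t)\le2\pi Lt+O(t^2).
$$
So \eqref{eq:init} holds with $a=0$ and $m=L/2$, and Proposition~\ref{prop:main} gives $\Vol(M)\le\pi\psi(L/2)$.

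If $\mu<1$ is not a Margulis number, there are two non-commuting geodesic loops at some point, each of length less than $\mu$. Their union has length less than $2\mu$, so $\Vol(M)<\pi\psi(\mu)$. Finally $\Vol(M)>0.9427$ for every $M$ by \cite{GMM,Mil}, while $\pi\psi(0.588)<0.939$.
\end{proof}

\subsection{The tube around a geodesic}

The \emph{tube radius} of a closed geodesic is half the least distance between two of its distinct lifts to $\HH^3$. Meyerhoff's estimate \cite{Mey}, on which \cite{MR2} is based, applies to geodesics of length less than about $0.107$. The next one applies to all lengths.

\begin{cor}
Assume that $\pi_1(M)$ is not abelian and let $V=\Vol(M)\le\infty$. A primitive closed geodesic $\gamma$ of length $\ell$ and tube radius $R$ satisfies
$$
\ell e^{2R}\ge2\big(1-e^{-V/\pi-\ell/2}\big).
$$
\end{cor}

\begin{proof}
Let $r>R$ and $m=\ell e^{2r}/2$. It is enough to prove $m\ge1-e^{-V/\pi-\ell/2}$, so we assume $m<1$. Let $K$ be the closed $r$-neighborhood of $\gamma$. A component of its preimage in $\HH^3$ contains two distinct lifts of $\gamma$, so its stabilizer is not abelian. Thus $K$ is an obstacle, or $K=M$.

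Comparison with the tube around one lift gives $\Vol(K)\le\pi\ell\sinh^2r$. It also gives the hypotheses of Corollary~\ref{cor:mean} with $a=\pi\ell\sinh2r$ and $\kappa=2\coth2r$, and then $(2+\kappa)a/4\pi=m$. In both cases we obtain
$$
V\le\pi\ell\sinh^2r+\frac{\pi\ell}2\sinh2r+\pi\psi(m)=\pi\log\frac1{1-m}-\frac{\pi\ell}2 .\qedhere
$$
\end{proof}

\section{The area of minimal surfaces}\label{sec:area}

In this section we prove Theorem B and the first part of Theorem C.

\subsection{An estimate for one side}

Let $\Sigma$ be a closed immersed minimal surface; we also write $\Sigma$ for its image. Let $\Omega$ be a non-empty union of components of $M\setminus\Sigma$. The unit normals of $\Sigma$ form a surface of area $2|\Sigma|$. Let $a(\Omega)$ be the area of the set of unit normals $\nu$ such that $\exp(s\nu)\in\Omega$ for all small $s>0$.

\begin{prop}\label{prop:side}
We have $a(\Omega)\ge2\pi(1-e^{-\Vol(\Omega)/\pi})$.
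\end{prop}

\begin{proof}
We may assume that $a=a(\Omega)$ is less than $2\pi$. The set $K=M\setminus\Omega$ is connected, and $\partial K\subset\Sigma\subset K$. By \eqref{eq:elem} it is an obstacle. On $\Omega$, the function $d$ is the distance to $\Sigma$.

If $\pm k$ are the principal curvatures of $\Sigma$, the normal exponential map has Jacobian $\cosh^2s-k^2\sinh^2s$. Before the first focal point, this is at most $\cosh^2s$ and its logarithmic derivative is at most $2\tanh s$. The usual comparison arguments (see \cite{HK}) give $\Delta d\le2\tanh d$ on $\Omega$ in the sense of distributions, and
\begin{equation}\label{eq:hk}
\Vol(K_t\setminus K)\le a\int_0^t\cosh^2s\,ds .
\end{equation}
So Corollary~\ref{cor:mean} applies with $\kappa=0$ and $m=a/2\pi$. It gives $\Vol(\Omega)\le-\pi\log(1-a/2\pi)$.
\end{proof}

\subsection{Stable surfaces with small mean curvature}\label{sec:bubble}

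For non-separating surfaces, and for Theorem C, we use Gromov's $\mu$-bubbles \cite{Gro}. Let $\rho$ be a smooth function on $M$ with $|\nabla\rho|\le1$, and let $\eps>0$. On $\{|\rho|<\pi/\eps\}$ we define
$$
h=\eps\tan(\eps\rho/2),\qquad\text{so that}\quad|\nabla h|\le\tfrac12(\eps^2+h^2).
$$
We call \emph{$\eps$-bubble} a closed connected embedded two-sided surface $S$ in this region such that $H=-h$ and
$$
\int_S|\nabla\phi|^2+(2-|A|^2+\partial_\nu h)\phi^2\ge0\qquad\text{for all }\phi .
$$
Here $A$ is the second fundamental form. These are the first and second order conditions for a minimizer of $P(E)+\int_Eh$.

\begin{lem}\label{lem:bubble}
There is a universal $\eps_0>0$ such that, for $\eps\le\eps_0$, every $\eps$-bubble of area at most $2\pi$ is a sphere or a torus.
\end{lem}

\begin{proof}
Otherwise there is a sequence of $\eps$-bubbles $S$, in varying manifolds, with $\eps\to0$, $\chi(S)\le-2$ and $|S|\le2\pi$. The quadratic form
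$$
Q(\phi,\phi)=\int_S|\nabla\phi|^2+\Big(2-|A|^2+\frac{\eps^2+h^2}2\Big)\phi^2
$$
is non-negative. The Gauss equation and the Gauss--Bonnet formula give
$$
0\le Q(1,1)=\Big(4+\frac{\eps^2}2\Big)|S|+4\pi\chi(S)-\frac12\int_Sh^2 .
$$
Hence $|S|\to2\pi$, $Q(1,1)\to0$ and $\int_Sh^2\le2\pi\eps^2$.

By \eqref{eq:elem}, $S$ is not elementary when $\eps$ is small. By the Margulis lemma it contains a point $x$ where the injectivity radius of $M$ is at least a universal constant $2r_0$. The monotonicity formula for surfaces with mean curvature in $L^2$ (see \cite{Sim}) bounds $|S\cap B(x,r_0)|$ from below. So there is $y\in S\cap B(x,r_0)$ with $h(y)=O(\eps)$. The formula for $h$ then shows that $h\to0$ in $C^1$ on $B(y,r_0)$.

The curvature of $S$ is uniformly bounded in $B(y,r_0/2)$. Indeed, the usual blow-up argument (see \cite{RST}) would otherwise produce a complete non-flat two-sided stable minimal surface in $\R^3$. So, along a subsequence, disks of a fixed radius around $y$ in $S$ converge in $C^2$ to a minimal disk $S_\infty\subset\HH^3$.

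For $\phi$ with compact support in this disk, $Q(1,\phi)^2\le Q(1,1)Q(\phi,\phi)\to0$. Thus $\int_{S_\infty}(2-|A|^2)\phi=0$, and $|A|^2=2$ on $S_\infty$. By the Gauss equation, $S_\infty$ has curvature $-2$. But its Hopf differential is holomorphic and has constant non-zero norm, so $S_\infty$ is flat. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:neck}
Let $W\subset M$ be an open set with compact boundary. If $W$ and $M\setminus W$ both have infinite volume, then $P(W)>2\pi$.
\end{cor}

\begin{proof}
Assume $P(W)\le2\pi$. By truncating and smoothing half the signed distance to $\partial W$, we get a smooth proper function $\rho$ with $|\nabla\rho|\le1$. We can arrange that it vanishes near $\partial W$, is non-positive on $W$ and is non-negative elsewhere. Choose $\eps\le\eps_0$ such that $\pm\pi/\eps$ are regular values of $\rho$. We minimize
\begin{equation}\label{eq:mu}
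P(E)+\int(1_E-1_W)h
\end{equation}
among the sets $E$ such that $E\triangle W$ is relatively compact in $\{|\rho|<\pi/\eps\}$. Since $h$ blows up at the boundary of this region, a minimizer exists, and its boundary components are $\eps$-bubbles (see \cite[Section 3]{CL}).

The integrand in \eqref{eq:mu} is non-negative, so $P(E)\le P(W)\le2\pi$. By Lemma~\ref{lem:bubble}, $\partial E$ consists of spheres and tori. Both $E$ and $M\setminus E$ have infinite volume, and this contradicts Corollary~\ref{cor:tori}.
\end{proof}

\subsection{The area estimate}

\begin{proof}[Proof of Theorem B]
Proposition~\ref{prop:side} with $\Omega=M\setminus\Sigma$ gives $2|\Sigma|\ge2\pi(1-e^{-V/\pi})$. This is the first inequality.

Now let $\Sigma$ be oriented. By analyticity, $\Sigma$ is a finite cover of a closed immersed minimal surface which is embedded outside a closed set of measure zero. If the degree is at least $2$, we apply the first inequality to that surface and get $|\Sigma|\ge2\pi(1-e^{-V/\pi})$, which is enough. So we assume that the degree is $1$. Let $\iota:\pi_1(M)\to\Z$ be the intersection number with $\Sigma$.

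Assume first that $\iota=0$. There is then a locally constant function $u:M\setminus\Sigma\to\Z$ which increases by $1$ when one crosses a sheet of $\Sigma$ positively. One of the sets $\{u\text{ even}\}$ and $\{u\text{ odd}\}$ has volume at least $V/2$; call it $\Omega$. At almost every point of $\Sigma$, exactly one unit normal points into $\Omega$. So $a(\Omega)=|\Sigma|$, and Proposition~\ref{prop:side} gives the result.

Assume now that $\iota$ has image $k\Z$ with $k\ge1$. Let $\widehat M$ be the infinite cyclic cover associated to $\ker\iota$, and let $\widehat\Sigma$ be the preimage of $\Sigma$. The function $u$ is now defined on $\widehat M\setminus\widehat\Sigma$, and $u\circ\sigma=u+k$ for a generator $\sigma$ of the deck group. Let $W$ be the interior of the closure of $\{u>0\}$.

The set $\widehat\Sigma$ is the union of the translates of a compact set, near which $u$ is bounded. Only finitely many of these translates meet $\partial W$, so $\partial W$ is compact. Almost every point of $\Sigma$ has at most one lift at which $u$ jumps from $0$ to $1$, so $P(W)\le|\Sigma|$. Both $W$ and its complement contain infinitely many disjoint translates of a small ball. Corollary~\ref{cor:neck} gives $|\Sigma|>2\pi$.
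\end{proof}

\subsection{Manifolds of large volume}

\begin{proof}[Proof of Theorem C (1)]
If $\boA_1(M)<2\pi$, there is a closed embedded minimal surface $\Sigma$ which is either orientable with $|\Sigma|<2\pi$, or non-orientable with $|\Sigma|<\pi$. We must bound $\Vol(M)$. In the second case we pass to the double cover defined by the intersection number modulo $2$ with $\Sigma$. There the preimage of $\Sigma$ is connected and orientable. So we only consider the first case. By the end of the preceding proof, $\Sigma$ separates.

Let $\Omega$ be a component of $M\setminus\Sigma$, let $K=M\setminus\Omega$ and let $d=\dist(\cdot,K)$. Choose a smooth function $\rho\ge0$ which vanishes near $K$ and satisfies $|\nabla\rho|\le1$ and $\rho\ge d/2-1$. Choose $\eps\in[\eps_0/2,\eps_0]$ such that $\pi/\eps$ is a regular value of $\rho$. We minimize \eqref{eq:mu}, with $W=K$, under the additional constraint $E\supset K$. A minimizer $E$ is connected, since another component could be removed. It satisfies $P(E)\le|\Sigma|<2\pi$.

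The surface $\Sigma$ is minimal and $h=0$ near it. So, by the maximum principle \cite{SW}, either $\partial E$ is disjoint from $\Sigma$ or $\partial E=\Sigma$. In the latter case the stability inequality holds for $\phi\ge0$, and hence for all $\phi$ by considering $|\phi|$. In both cases the components of $\partial E$ are $\eps$-bubbles, so they are spheres or tori.

By \eqref{eq:elem}, $E$ is not elementary. So Corollary~\ref{cor:tori} gives $\Vol(M\setminus E)\le\pi$. On $E$ we have $d\le D:=2+4\pi/\eps_0$. By \eqref{eq:hk},
$$
\Vol(\Omega)\le\pi+2\pi\int_0^D\cosh^2s\,ds .
$$
This holds for both components of $M\setminus\Sigma$.
\end{proof}

\section{Manifolds with $\boA_1<2\pi$}\label{sec:ex}

In this section we prove the second part of Theorem C. The examples are Dehn fillings of two manifolds with one cusp.

\subsection{A sweep-out starting from the cusp}

Let $M$ have finite volume and one cusp. We use the upper half-space $\{(x,z)\in\R^2\times(0,\infty)\}$, with $\infty$ a parabolic fixed point of $\pi_1(M)$. Let $T$ be the quotient of $\R^2$ by the stabilizer of $\infty$. Let $\mathcal B$ be the orbit of the horoball $\{z\ge1\}$. Let $Z\subset\R^2$ be the set of base points of the horoballs in $\mathcal B$ which have Euclidean diameter $1$.

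\begin{lem}\label{lem:sweep}
Assume that every point of $\R^2$ is at distance at most $1$ from $Z$. If the finite volume manifolds $M_i$ converge geometrically to $M$, then $\limsup\boA_1(M_i)\le|T|$.
\end{lem}

\begin{proof}
Let $\beta$ be the minimum of the signed distances to the horoballs of $\mathcal B$. It defines a function on $M$ which is bounded above. For $t$ near $-\infty$, the level set $\{\beta=t\}$ is a flat torus in the cusp. For every $t$, it is the projection of the set of points $(x,e^{-t})$ for which no horoball of $\mathcal B$ has smaller signed distance than $\{z\ge1\}$. So its area is at most $e^{2t}|T|\le|T|$ if $t\le0$.

Let $t>0$ and $r=(1-e^{-2t})^{1/2}$. If $\zeta\in Z$ and $|x-\zeta|<r$, then $(x,e^{-t})$ lies under the unit hemisphere centered at $\zeta$. So it is strictly closer to the horoball based at $\zeta$. The Voronoi cell of $\zeta$ with respect to $Z$ is convex and lies in the closed unit disk around $\zeta$. Its image by the homothety of center $\zeta$ and ratio $r$ therefore lies both in the cell and in the closed disk of radius $r$. So the excluded points $x$ cover at least a fraction $r^2$ of $T$, and
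$$
|\{\beta=t\}|\le e^{2t}(1-r^2)|T|=|T| .
$$

In \cite[Section 6]{MR2}, a closed Riemannian manifold $D(M)$ is built by cutting the cusp along a small flat torus and gluing in a solid torus. This solid torus is foliated by tori of no larger area, which shrink to its core. For a suitable choice of $D(M)$, it is proved in \cite[Section 7]{MR2} that $\limsup\boA_1(M_i)$ is at most the Almgren--Pitts width of $D(M)$.

By \cite[Theorem 5.1]{Zho} (see \cite[Section 5.3]{MR2}), this width is at most the supremum of the perimeters in any $L^1$-continuous family of sets going from $\emptyset$ to $D(M)$. The tori just mentioned, followed by the level sets of $\beta$, bound such a family. All its perimeters are at most $|T|$.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem C (2)]
By Thurston's theorem \cite{Thu}, the Dehn fillings of $M$ along a sequence of distinct slopes are eventually hyperbolic. They converge geometrically to $M$ and give infinitely many manifolds.

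Let $M$ be the figure-eight knot complement. It is made of two regular ideal tetrahedra \cite{Thu}. We choose the horoballs which are tangent along all the edges. Then $T$ is made of eight equilateral triangles of side $1$, whose vertices are in $Z$. So Lemma~\ref{lem:sweep} applies with $|T|=2\sqrt3<2\pi$. The knot has tunnel number one, so its hyperbolic fillings have Heegaard genus $2$.

Now let $M$ be the once-punctured torus bundle with monodromy
$$
\begin{pmatrix}1&1\\0&1\end{pmatrix}^2\begin{pmatrix}1&0\\1&1\end{pmatrix}^2=\begin{pmatrix}5&2\\2&1\end{pmatrix}.
$$
Its layered ideal triangulation \cite{FH} has four tetrahedra and four edges $e_j,f_j$ ($j\in\Z/2\Z$). For each $j$, one tetrahedron has the pairs of opposite edges $(e_j,e_j)$, $(f_j,f_j)$, $(f_{j-1},f_{j+1})$. Another one has the pairs $(e_j,e_{j+1})$, $(f_j,f_j)$, $(f_{j+1},f_{j+1})$. Thus the edges $e_j$ have valence $4$ and the edges $f_j$ have valence $8$.

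We give each tetrahedron the dihedral angle $\pi/2$ along its two edges of type $e$, and $\pi/4$ along the other four. It can then be placed with vertices $\infty,0,s,is$, where $s=2^{-1/4}$. At these vertices we take the horoball $\{z\ge1\}$ and the horoballs of diameters $2^{-1/2},1,1$. They are tangent along the edges of type $f$, and at distance $\frac12\log2$ along the edges of type $e$. The face pairings preserve these distances, so they preserve the horoballs. The angles around each edge add up to $2\pi$. So this is the complete hyperbolic structure of $M$.

The torus $T$ is made of sixteen right isosceles triangles with legs of length $s<1$, and their acute vertices are in $Z$. Every point of such a triangle is within distance $s$ of an acute vertex. So Lemma~\ref{lem:sweep} applies with $|T|=8s^2=4\sqrt2<2\pi$.

A once-punctured torus bundle has tunnel number at most two, so the fillings of $M$ have Heegaard genus at most $3$. The monodromy is the identity modulo $2$, so $H_1(M;\Z/2\Z)$ has dimension $3$. Infinitely many slopes are congruent modulo $2$ to the boundary of the fiber, which is null-homologous. Filling along such a slope does not change $H_1(\cdot\,;\Z/2\Z)$. So these fillings have Heegaard genus exactly $3$.
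\end{proof}

\appendix

\section{The regularity of the minimizers}\label{sec:app}

We use the notation of Section~\ref{sec:obst}. The set $K_t$ is not smooth, but it is a union of balls of a fixed radius, and this is enough. The first step below follows Barozzi and Massari \cite{BM}. The second is the classical argument for the obstacle problem (see \cite{Caf}).

\begin{lem}\label{lem:reg}
Let $E$ minimize $\Phi$ among the sets containing $K_t$. Up to a null set, $E$ is an open set containing $K_t$ whose boundary is locally of class $C^{1,1}$. Outside $\overline{K_t}$, this boundary is smooth with $H=-\lambda$.
\end{lem}

\begin{proof}
\emph{Step 1: $C^{1,\alpha}$ regularity.} Let $O$ be a bounded open set. Choose $r<t$ smaller than the injectivity radius on the $t$-neighborhood of $O$. Then $K_t\cap O$ is covered by countably many embedded balls of radius $r$ contained in $K_t$. Let $Y$ be their union.

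On such a ball $B$, with radial coordinate $\varrho$, the vector field $\frac{\sinh\varrho}{\sinh r}\partial_\varrho$ has norm at most $1$ and divergence at most $\Lambda=3\coth r$. It is the unit normal along $\partial B$. For any set $E'$ of finite perimeter, the divergence theorem on $B\setminus E'$ gives
$$
P(E'\cup B)\le P(E')+\Lambda\Vol(B\setminus E').
$$
We add the balls one at a time and use lower semi-continuity. This gives the same inequality with $Y$ in place of $B$.

If $E\triangle E'\subset O$, then $E'\cup Y$ contains $K_t$, so $\Phi(E)\le\Phi(E'\cup Y)$. Since $Y\subset E$, we obtain
$$
P(E)\le P(E')+(\Lambda+\lambda)\Vol(E\triangle E').
$$
In dimension $3$, a set with this property agrees in $O$, up to a null set, with an open set whose boundary is of class $C^{1,\alpha}$ (see \cite{Tam} and \cite[Part III]{Mag}). This open set contains $K_t\cap O$. The same inequality shows that the weak mean curvature of $\partial E$ is bounded in $O$. Outside $\overline{K_t}$ there is no constraint, so there $\partial E$ is smooth with $H=-\lambda$.

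\emph{Step 2: $C^{1,1}$ regularity.} In local coordinates we write $E=\{x_3<u(x_1,x_2)\}$ with $u\in C^{1,\alpha}$. The weak mean curvature is bounded, so difference quotients give $u\in W^{2,2}_{loc}$. Almost everywhere we then have
$$
a^{ij}\partial_{ij}u=q,
$$
where the coefficients $a^{ij}$ are uniformly elliptic and $C^\alpha$, and $q$ is bounded. Let $I$ be the closed set of points $x$ with $(x,u(x))\in\partial K_t$. Outside $I$ we have $H=-\lambda$, so there $q$ coincides with a function of $(x,u,Du)$ which is $C^\alpha$ on the whole domain.

Let $y\in I$, and let $l_y$ be the affine function tangent to $u$ at $y$. The point $(y,u(y))$ lies on the boundary of a ball of radius $r$ contained in $E$. So $u\ge l_y-c|x-y|^2$ near $y$, with $c$ locally uniform. On the disk of small radius $\delta$ around $y$, the function $u-l_y+c\delta^2$ is non-negative, and it equals $c\delta^2$ at $y$. The Harnack inequality \cite[Theorems 9.20 and 9.22]{GT} then gives
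\begin{equation}\label{eq:quad}
|u-l_y|\le c'|x-y|^2\quad\text{near }y,
\end{equation}
with locally uniform constants. This bounds $D^2u$ almost everywhere on $I$.

Finally let $x\notin I$ be at a small distance $\delta$ from $I$, and let $y\in I$ be a nearest point. We apply the interior Schauder estimate to $u-l_y$ on the disk of radius $\delta$ around $x$. By \eqref{eq:quad}, it bounds $D^2u(x)$ independently of $\delta$. So $u\in W^{2,\infty}_{loc}$.
\end{proof}

\end{document}
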